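\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sN}{\mathsf N}
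\newcommand{\sE}{\mathsf E}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Multi-ring vortex sheet solutions of the Euler equations \\ without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions of the three-dimensional incompressible Euler equations which exist for all large times and converge to a sum of vortex rings travelling in arbitrary directions. The rings are thin toroidal vortex sheets without surface tension, and their cores are either hollow or filled with a fluid not heavier than the ambient one. Their number, sizes, axes and positions are arbitrary, provided that their velocities are distinct. The solutions are obtained as holomorphic functions of time in a sector.
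\end{abstract}

\maketitle

\section{Introduction}
\subsection{Vortex sheets and vortex rings}
Consider two ideal fluids in $\R^3$, separated by a closed surface $\Sigma(t)$ which may have several components. The fluid in the exterior region $\Omega^+(t)$ has density $\varrho^+=1$, and the fluid in the interior region $\Omega^-(t)$ has density $\varrho^-=\varrho\in[0,1]$. If all the vorticity is carried by $\Sigma(t)$, the equations of motion are
\begin{equation}\label{eq:euler}
\begin{gathered}
\varrho^\pm(\partial_tu^\pm+u^\pm\cdot\nabla u^\pm)+\nabla p^\pm=0,\qquad \div u^\pm=0,\qquad\curl u^\pm=0\qquad\text{in }\Omega^\pm(t),\\
u^+\cdot\bn=u^-\cdot\bn=\text{normal velocity of }\Sigma(t),\qquad p^+=p^-\qquad\text{on }\Sigma(t),
\end{gathered}
\end{equation}
with $u^+\to0$ at infinity. For $\varrho=1$, solutions of \eqref{eq:euler} are weak solutions of the usual Euler equations in $\R^3$, called \emph{vortex sheets}. For $\varrho=0$, they describe cavities of fixed volume, in each of which the pressure depends only on time.

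System \eqref{eq:euler} has travelling waves for which the surface is a thin torus, the inner fluid moves rigidly, and the outer fluid circulates around the core. These rings were studied by Hicks \cite{Hicks} and Pocklington \cite{Pock}, and constructed rigorously by Meyer and Seis \cite{MS}. The mutual action of distant vortex rings moving in different directions was computed formally by J.~J.~Thomson \cite{Thomson} in 1883. The question addressed here is whether such a motion takes place: given several rings with distinct velocities, is there an exact solution which converges to their sum as $t\to\infty$?

The rigorous results on the dynamics of several rings that we know of assume that all the rings have a common axis of symmetry. In this class, and for distributed vorticity, D\'avila, del Pino, Musso and Wei \cite{DPMW} constructed leapfrogging rings on finite time intervals, Garc\'ia, Hassainia and Hmidi \cite{GHH} constructed time-periodic ones, and Sim \cite{Sim} proved the stability of two Hill's vortices moving apart. In the plane, D\'avila, del Pino, Musso and Parmeshwar \cite{DPMP} constructed a solution converging to two vortex pairs with opposite velocities, and Abe, Jeong and Yao \cite{AJY} proved the stability of sums of Lamb dipoles.

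For $\varrho>0$ the Cauchy problem for \eqref{eq:euler} is ill-posed in Sobolev spaces, because of the Kelvin--Helmholtz instability \cite{Ebin}. Analytic vortex sheets exist for a short time, by Sulem, Sulem, Bardos and Frisch \cite{SSBF}, and Enciso, Fern\'andez and Meyer \cite{EFM} obtained them as limits of thin vortex layers. Global planar sheets close to a straight line were constructed by Duchon and Robert \cite{DR} and by Caflisch and Orellana \cite{CO}.

In the language of dispersive equations, we are looking for a \emph{multi-soliton}. Multi-solitons are usually obtained by solving backwards in time, with the help of an energy which is coercive up to finitely many directions, see \cite{Martel,CMM,KMR}. When the interactions decay exponentially, one can instead use an approximate solution whose error decays faster than the linearised flow grows, as Ming, Rousset and Tzvetkov \cite{MRT} did for water waves. In our problem the energy is indefinite on spaces of infinite dimension, and the interactions decay only like $t^{-3}$.

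\subsection{Statement of the result}
We use the following case of the main theorem of \cite{MS} (no surface tension, no inner circulation). By the \emph{aspect ratio} of a torus of revolution we mean the length of its meridian divided by the length of the circle described by the centroid of its cross-section.

\begin{theorem}[Meyer and Seis]\label{thm:MS}
There is a one-parameter family of smooth tori of revolution $\Sigma$, whose aspect ratios $\eps$ take all small positive values, with the following properties. Each torus is symmetric about a plane orthogonal to its axis. There are a vector $v\neq0$ parallel to the axis and an axisymmetric field $u_*$ without swirl outside $\Sigma$, smooth up to $\Sigma$, such that $\div u_*=0$, $\curl u_*=0$, $u_*\to0$ at infinity, and on $\Sigma$ the field $u_*-v$ is tangent and has constant non-zero length. As $\eps\to0$, the meridian, centred and rescaled to have length $2\pi$, converges to the unit circle in $C^\infty$.
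\end{theorem}

We extend $u_*$ by $v$ inside $\Sigma$. Then $u_*(x-vt)$ solves \eqref{eq:euler} for every $\varrho$.

\begin{definition}
A \emph{ring} is a triple $(\Sigma,u_*,v)$, centred at the origin, obtained from a member of this family by a rotation and by rescaling space and time.
\end{definition}

In particular, the size of a ring and its velocity $v\in\R^3\setminus\{0\}$ can be prescribed independently.

\begin{mainthm}\label{thm:main}
There exists $\eps_0>0$ with the following property. Let $\varrho\in[0,1]$, let $n\geq3$ be an integer, let $(\Sigma_j,u_{*,j},v_j)$, $1\leq j\leq J$, be rings of aspect ratios less than $\eps_0$, and let $x_1,\ldots,x_J\in\R^3$. Assume that $v_i\neq v_j$ for $i\neq j$. Then there exist $T,C>0$ and a solution of \eqref{eq:euler} on $(T,\infty)$ such that
\[
\Sigma(t)=\bigcup_{j=1}^J\big\{q_j(t)+y+h_j(t,y)\bn_j(y):y\in\Sigma_j\big\},
\]
where $\bn_j$ is the outward unit normal of $\Sigma_j$, the functions $t\mapsto q_j(t)\in\R^3$ and $t\mapsto h_j(t)\in H^{n+1}(\Sigma_j)$ are real analytic, and
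\begin{equation}\label{eq:main}
t^{-1}|q_j(t)-x_j-v_jt|+|q_j'(t)-v_j|+\|h_j(t)\|_{H^{n+1}}+\|\partial_th_j(t)\|_{H^n}\leq Ct^{-3}.
\end{equation}
The circulation around the $j$-th component is that of $u_{*,j}$, and the velocity field satisfies
\begin{equation}\label{eq:main-L2}
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^Ju_{*,j}(\cdot-x_j-v_jt)\Big\|_{L^2(\R^3)}=0.
\end{equation}
\end{mainthm}

\begin{remark}
No symmetry and no lower bound on the relative speeds is assumed. To our knowledge, these are the first solutions of the Euler equations, global forward in time, which describe several vortex rings without a common axis. By reversing time, we also obtain rings coming in from infinity.
\end{remark}

\begin{remark}
We do not claim that the solution is unique or stable. The corresponding problem for rings with bounded vorticity is not settled here. Their cores carry inertial waves, which are not covered by the analysis in Section~\ref{sec:resolvent}.
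\end{remark}

\subsection{Outline of the proof}
We look for a solution which is holomorphic in $t$ in a sector of opening slightly less than $\pi$. On such functions, $-\partial_t$ has its spectrum in a narrow sector around $(0,\infty)$. We therefore need to know the linearised problem only on exponentials $e^{-st}$ with $\arg s$ small, and the Kelvin--Helmholtz exponents lie outside this range. Solving in sectors is classical for irregular singular points of ordinary differential equations \cite{Wasow}; for nonlinear partial differential equations, see Costin and Tanveer \cite{CT}.

Two difficulties remain. Firstly, for infinitely many azimuthal wave numbers $m$ a ring carries waves of almost zero frequency. This is the resonance behind the instability of Widnall and Tsai \cite{WT}, and it makes the resolvent lose derivatives. We prove that the loss is at most $(1+|m|/|s|)^2$ for large $|m|$, apart from at most one real pole. Secondly, this loss has to be recovered in a quasilinear problem. Here we use that a distant ring excites the mode $m$ only through spherical harmonics of degree at least $|m|$. We can thus require the mode $m$ to decay like $t^{-|m|/10}$, and then each integration in time gains a factor $1/|m|$, as in the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}. The loss of derivatives becomes a loss of $t^2$, which is acceptable because the interactions are of size $t^{-3}$.

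Section~\ref{sec:one} contains the equation for one ring, Section~\ref{sec:resolvent} the resolvent estimates, and Section~\ref{sec:time} the solution of the linear equation. Theorem~\ref{thm:main} is proved in Section~\ref{sec:many}.

\section{One ring}\label{sec:one}
\subsection{Motion in an incident flow}
Fix a ring $(\Sigma,u_*,v)$, with outward normal $\bn$, exterior $\Omega^+$ and interior $\Omega^-$. Fix $R$ such that $\Sigma\subset B_{R/4}$. All function spaces are complex. We write $H_0^n$ for the functions of mean zero in $H^n(\Sigma)$, and $\dot H^n:=H^n(\Sigma)/\C$. Let $\Pi$ be the orthogonal projection in $L^2(\Sigma)$ onto $\{b\cdot\bn:b\in\C^3\}$. Let $\cH$ be the space of harmonic functions $\varphi=\sum_{l\geq1}\varphi_l$ on $B_R$, where $\varphi_l$ is homogeneous of degree $l$, with the norm $\sum_l\|\varphi_l\|_{L^2(\partial B_R)}$.

For small $\eta$, define $h=h(y,\eta)$ by $\int_0^h\det(\mathrm{Id}+z\,\mathrm d\bn(y))\ud z=\eta$. If $\eta\in H_0^{n+1}$ is small and real, then $X_\eta(y):=y+h(y,\eta(y))\bn(y)$ parametrises a surface $\Sigma_\eta$ which encloses the same volume as $\Sigma$. The state of the ring is described by
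\[
\bu=(\eta,\xi,\varphi)\in\cU:=H_0^{n+1}\times H_0^n\times\cH,
\]
where $\xi$ is a normal velocity and $\varphi$ is the potential of the incident flow. We define $w,b\in\C^3$ and a vector field $Y$ on $\Sigma$ by
\[
w:=\nabla\varphi(0),\qquad b\cdot\bn:=\Pi\xi,\qquad Y:=v+w+b+\partial_\eta h\,\big((1-\Pi)\xi\big)\,\bn.
\]

Let $\bu$ be small and real. We identify $\Sigma$ with $\Sigma_\eta$ by $X_\eta$. The flux of $Y$ through $\Sigma_\eta$ is $\int_\Sigma(1-\Pi)\xi=0$. Let $u^-$ be the gradient of a harmonic function inside $\Sigma_\eta$ with the same normal component as $Y$. Let $u^{\rm s}$ be the divergence-free and curl-free field outside $\Sigma_\eta$ which tends to zero at infinity, has the same circulation as $u_*$, and is such that $u^+:=u^{\rm s}+\nabla\varphi$ has the same normal component as $Y$. Regarding vector fields as $1$-forms, we define two functions on $\Sigma$, modulo constants, by
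\begin{align*}
\mathrm d\Psi(\bu)&:=X_\eta^*(u^+-\varrho u^-)-X_0^*(u_*-\varrho v),\\
Q(\bu)&:=\tfrac12|u^+|^2-u^+\cdot Y-\varrho\big(\tfrac12|u^-|^2-u^-\cdot Y\big),
\end{align*}
where $u_*$ stands for its exterior trace. Finally, let $G(y):=(4\pi|y|)^{-1}$ and define $\cM(\bu)$ by
\begin{equation}\label{eq:layer}
u^{\rm s}(y)=\nabla\int_{\partial B_R}G(y-y')\cM(\bu)(y')\ud y',\qquad|y|>R.
\end{equation}
Since $u^{\rm s}$ has zero flux, $\cM(\bu)$ belongs to the space $L_0^2(\partial B_R)$ of functions of mean zero.

\begin{lemma}\label{lem:analytic}
The maps $\Psi,Q,\cM$ extend holomorphically to a neighbourhood of $0$ in $\cU$, with values in $\dot H^{n+1}$, $\dot H^n$ and $L^2_0(\partial B_R)$ respectively. They commute with complex conjugation and with rotations about the axis. Moreover, $\Psi(0)=0$ and $Q(0,0,w\cdot y)=0$ for all small $w$.
\end{lemma}
\begin{proof}
Extend $h\bn$ by a fixed real linear operator to a field in $H^{n+3/2}(\R^3)$ supported in $B_{R/2}$. This extends $X_\eta$ to a diffeomorphism $X$ of $\R^3$. Let $F$ be its Jacobian matrix and $A:=(\det F)F^{-1}F^{-T}$. We have $X^*u^{\rm s}=u_*+\nabla\phi^+$, where
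\[
\div\big(A(u_*+\nabla\phi^+)\big)=0\ \text{ in }\Omega^+,\qquad
A(u_*+\nabla\phi^+)\cdot\bn=(Y-\nabla\varphi\circ X)\cdot(\det F)F^{-T}\bn\ \text{ on }\Sigma.
\]
The matrix $A-\mathrm{Id}$ is compactly supported and small in the algebra $H^{n+1/2}$, and the boundary datum is in $H_0^n$. Both depend holomorphically on $\bu$, because $\varphi$ extends holomorphically to a fixed complex neighbourhood of $\overline{B_{R/2}}$. The problem $\Delta\phi=\div f$, $\partial_\bn\phi=f\cdot\bn+g$ defines a bounded map $(f,g)\mapsto\nabla\phi$ from $H^{n+1/2}(\Omega^\pm)\times H_0^n$ to $H^{n+1/2}(\Omega^\pm)$. Hence a Neumann series gives $\nabla\phi^+\in H^{n+1/2}(\Omega^+)$ as a holomorphic function of $\bu$. The same applies to $X^*u^-=v+\nabla\phi^-$. Since $\Psi=\phi^++\varphi\circ X-\varrho\phi^-$, the first assertion follows by taking traces. The symmetries hold for real $\bu$ by definition, hence for all $\bu$.

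If $\bu=(0,0,w\cdot y)$, then $u^+=u_*+w$ and $u^-=Y=v+w$. Thus $Q=\frac12|u_*-v|^2-\frac12(1-\varrho)|v+w|^2$, which is constant on $\Sigma$.
\end{proof}

Suppose that $\bu(t)$ and $q(t)\in\R^3$ are real $C^1$ curves, with $\bu(t)$ small, such that
\begin{equation}\label{eq:kinematic}
\partial_t\eta=(1-\Pi)\xi,\qquad q'=v+w+b.
\end{equation}
Then $Y=\partial_t(q+X_\eta)$, so the fields $u^\pm(t,x-q(t))$ satisfy the kinematic conditions in \eqref{eq:euler} on $q+\Sigma_\eta$. Their circulations are constant, so their time derivatives are gradients, and the momentum equations define pressures $p^\pm$ near the surface up to functions of $t$. If $u$ is curl-free, the time derivative of its pull-back by $q+X_\eta$ is the pull-back of $\partial_tu$ plus $\mathrm d(u\cdot Y)$. Therefore
\begin{equation}\label{eq:bernoulli}
\partial_t\Psi(\bu)+Q(\bu)=p^--p^+\qquad\text{modulo constants.}
\end{equation}

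\subsection{The linearised equation}
For $f$ of mean zero, let $N^\pm f:=\mp\phi|_\Sigma$, where $\phi$ is harmonic in $\Omega^\pm$, has finite energy and satisfies $\partial_\bn\phi=f$. These are elliptic pseudodifferential operators of order $-1$, see \cite[Chapter 7]{Taylor}. Let $U:=u_*-v$, and let $\gamma>0$ be the curvature of the meridian. We set
\[
\cP(s)\zeta:=(s-U\cdot\nabla)N^+\big(s\zeta-\div_\Sigma(\zeta U)\big)+\varrho s^2N^-\zeta+\gamma|U|^2\zeta,\qquad D:=-\partial_t.
\]
The operator $\cP(s)$ maps $H_0^{n+1}$ to $\dot H^n$.

\begin{lemma}\label{lem:linearisation}
Let $\zeta(t)$ be a smooth curve in $H_0^{n+1}$ and $\bu:=((1-\Pi)\zeta,\partial_t\zeta,0)$. Then
\[
\partial_t\Psi'(0)\bu+Q'(0)\bu=-\cP(D)\zeta.
\]
In particular, $\cP(0)\Pi=0$.
\end{lemma}
\begin{proof}
We can assume that $\zeta$ is real. By \eqref{eq:bernoulli}, the left hand side is the variation of $p^--p^+$ under a motion whose infinitesimal normal displacement is $\zeta$. The tangential displacement plays no role, because the unperturbed jump is constant. In the frame moving with velocity $v$, let $\phi^\pm$ be the variations of the potentials at a fixed point. The kinematic conditions give $\partial_\bn\phi^+=\partial_t\zeta+\div_\Sigma(\zeta U)$ and $\partial_\bn\phi^-=\partial_t\zeta$. By Bernoulli's law, the variation of $p^--p^+$ is
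\[
(\partial_t+U\cdot\nabla)\phi^++\tfrac12\zeta\,\partial_\bn|U|^2-\varrho\,\partial_t\phi^-.
\]
It remains to note that $\frac12\partial_\bn|U|^2=\bn\cdot(U\cdot\nabla)U=-\gamma|U|^2$.
\end{proof}

\section{Resolvent estimates}\label{sec:resolvent}
Let $\theta$ be the azimuthal angle. We say that a function proportional to $e^{im\theta}$ is \emph{in the mode} $m$, and we denote by $\cP_m(s)$ the restriction of $\cP(s)$ to this mode. Let $\la m\ra:=1+|m|$ and $\cS_\beta:=\{s\neq0:|\arg s|\leq\beta\}$. For an operator $\cR$ acting in one mode, we set
\[
[\cR]_s:=\max_{\nu\in\{n,n+1\}}\ \sum_{i=0}^2|s|^i\|\cR\|_{\dot H^\nu\to H^{\nu+1-i}}.
\]

\begin{proposition}\label{prop:resolvent}
There is an absolute constant $\eps_0>0$ such that, for every ring of aspect ratio $\eps<\eps_0$, there exist $\beta\in(0,1)$, $C>0$, $m_0\geq3$ and finite, possibly empty, products
\[
B_m(s)=B_{-m}(s)=\prod_i\frac{s-\mu_{m,i}}{s+\mu_{m,i}},\qquad\mu_{m,i}>0,
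\]
such that $\cR_m(s):=B_m(s)\cP_m(s)^{-1}$ is holomorphic near $\cS_\beta$ and has the following properties on $\cS_\beta$.
\begin{enumerate}[(i)]
\item For all $m$, $[\cR_m(s)]_s\leq C(1+\la m\ra/|s|)^2$.
\item If $|m|>m_0$, then either $B_m=1$, or $B_m$ has a single factor, with zero $\mu_m$, and $\mu_m[\cR_m(s)]_s\leq C(1+\la m\ra/|s|)$.
\item If $|m|\leq3$, then $[(1-\Pi)\cR_m(s)]_s\leq C(1+1/|s|)$.
\end{enumerate}
\end{proposition}

The statement is invariant under rescaling, so in this section we assume that the meridian has length $2\pi$ and that $|U|=1$ on $\Sigma$. Here $c$ and $C$ denote absolute constants, $C_\eps$ may depend on the ring and on $n$, and $o(1)$ refers to $\eps\to0$ and is uniform in $m$ and $\varrho$.

\subsection{The Neumann operators}
Let $\sigma\in\R/2\pi\Z$ be the arclength on the meridian, measured from the outer equator and oriented so that $U\cdot\nabla=-\partial$, where $\partial:=\partial_\sigma$. Let $r$ be $\eps$ times the distance to the axis, so that $r=1+O(\eps)$ near the meridian, and let $\kappa:=\eps|m|$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the product and the norm of $L^2(\mathrm d\sigma)$, and $f_k$ for the coefficients of $f$ in the orthonormal Fourier basis. In terms of $\chi:=r\zeta$, we have $\cP_m(s)\zeta=P(s)\chi$, where
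\[
P(s):=(s+\partial)\sN^+(s+\partial)+\varrho s^2\sN^-+a,\qquad\sN^\pm:=N^\pm r^{-1},\qquad a:=\gamma/r.
\]
By Theorem~\ref{thm:MS}, $a\to1$ in $C^\infty$. If $m=0$, then $\chi$ has mean zero and $P(s)\chi$ is taken modulo constants, which means that the frequency $k=0$ is omitted. The operators $\sN^\pm$ and $a$ are real, symmetric, and commute with the reflection $\iota:\sigma\mapsto-\sigma$. Hence
\begin{equation}\label{eq:symmetries}
\iota P(s)\iota=P(-s),\qquad\overline{P(s)\chi}=P(\bar s)\bar\chi.
\end{equation}
The Dirichlet principle reads
\begin{equation}\label{eq:dirichlet}
\la\sN^\pm f,f\ra=\sup_\phi\big(2\Re\la f,\phi\ra-\cE^\pm(\phi)\big),\qquad\cE^\pm(\phi):=\int\big(r|\nabla\phi|^2+\kappa^2r^{-1}|\phi|^2\big),
\end{equation}
where the integral is over the meridian section of $\Omega^\pm$. The maximiser has trace $\sN^\pm f$.

For $k\neq0$, the corresponding quantity for the exterior of a straight cylinder is $1/g_k(\kappa)$, where
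\begin{equation}\label{eq:gk}
g_k(\kappa):=\min_{\phi(1)=1}\int_1^\infty\Big(|\phi'|^2+\Big(\frac{k^2}{\rho^2}+\kappa^2\Big)|\phi|^2\Big)\rho\ud\rho.
\end{equation}
We have $|k|\leq g_k(\kappa)\leq|k|+\kappa$; for the upper bound, take $\phi=\rho^{-|k|}e^{-\kappa(\rho-1)}$ and integrate by parts. The function $g_k$ is continuous, and $g_k(\kappa)/k^2$ is strictly decreasing in $|k|$.

\begin{lemma}\label{lem:neumann}
If $f_0=0$, then
\begin{equation}\label{eq:N-zero}
\la\sN^+f,f\ra=(1+o(1))\sum_{k\neq0}\frac{|f_k|^2}{g_k(\kappa)},\qquad
\la\sN^-f,f\ra\leq(1+o(1))\sum_{k\neq0}\frac{|f_k|^2}{\max(|k|,\kappa-1)}.
\end{equation}
For arbitrary $f$ and $m\neq0$,
\begin{gather}
\la\sN^+f,f\ra\geq\frac{c|f_0|^2}{1+\kappa}+(1-o(1))\sum_{k\neq0}\frac{|f_k|^2}{|k|+\kappa},\label{eq:N-lower}\\
\la\sN^\pm f,f\ra\leq C\sum_k\frac{|f_k|^2}{|k|+\kappa}\qquad\text{if }\kappa\geq1.\label{eq:N-upper}
\end{gather}
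If $|m|=1$, then $\eps^2\la\sN^+1,1\ra=o(1)$.
\end{lemma}
\begin{proof}
Fix $L\geq2$. A diffeomorphism of the meridian plane, $C^1$-close to an isometry, maps the unit circle to the meridian and preserves arclength. In the new polar coordinates, the density of $\cE^\pm$ on $\{\rho<L\}$ is $(1+o(1))(|\nabla\phi|^2+\kappa^2|\phi|^2)$.

We bound $\sN^+$ from above by discarding the region $\rho>L$ in \eqref{eq:dirichlet}, and from below by using only functions which vanish there. The two model problems are diagonal in $k$, with eigenvalues $1/g_k^N$ and $1/g_k^D$. Here $g_k^N\leq g_k^D$ are the minima in \eqref{eq:gk} over $(1,L)$, without and with the condition $\phi(L)=0$. If $k\neq0$, the energy controls $\int|\phi|^2\rho^{-1}\ud\rho$, so multiplication by $1-\log\rho/\log L$ shows that
\[
g_k^N\leq g_k\leq g_k^D\leq(1+1/\log L)^2g_k^N.
\]
Also, $g_0^D\leq C(1+\kappa)$. Since $L$ is arbitrary, we obtain \eqref{eq:N-lower} and the first part of \eqref{eq:N-zero}. The last assertion follows in the same way, because $\kappa^{-2}g_0^N\to(L^2-1)/2$ as $\kappa\to0$.

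In the unit disc, the minimum corresponding to \eqref{eq:gk} is at least $|k|$. It is also at least $\kappa-1$, since for $g=\kappa-1\geq0$ we have
\[
g|\phi(1)|^2=g\int_0^1(\rho^2|\phi|^2)'\ud\rho\leq\int_0^1\big(|\phi'|^2+(g^2+2g)|\phi|^2\big)\rho\ud\rho.
\]
This gives the second part of \eqref{eq:N-zero}. Finally, \eqref{eq:N-upper} follows from the trace inequality $\sum_k(|k|+\kappa)|\phi_k|^2\leq C\cE^\pm(\phi)$, valid for $\kappa\geq1$.
\end{proof}

For large $\kappa$ we need one more order of precision. Set $\sE^\pm:=\kappa\sN^\pm-1$ and
\[
\|g\|_*^2:=\kappa^{-1}\|g\|^2+\kappa^{-2}\|\partial g\|^2,\qquad\|f\|_-^2:=\sum_k\frac{\kappa}{\kappa+|k|}|f_k|^2.
\]

\begin{lemma}\label{lem:layer}
If $\kappa\geq1$, then $|\la\sE^\pm g,f\ra|\leq C\|g\|_*\min(\|f\|_*,\|f\|_-)$.
\end{lemma}
\begin{proof}
We omit the sign. Let $x\in[0,\frac12]$ be the distance to the meridian, and let $\psi(x)$ be a cut-off function equal to $1$ near $0$. The area element is $(1+O(x))\ud x\ud\sigma$, and $r=r(\sigma)+O(x)$. We integrate the $x$-derivative of $\psi|\phi|^2$ times the area density, and use $2\kappa|\phi||\partial_x\phi|\leq r|\partial_x\phi|^2+\kappa^2r^{-1}|\phi|^2$. This gives $\kappa\|\phi\|^2\leq(1+C/\kappa)\cE(\phi)$, thus
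\[
\kappa\la\sN g,g\ra\leq\|g\|^2+C\|g\|_*^2.
\]
On the other hand, for $\phi_g:=\kappa^{-1}g(\sigma)\psi(x)e^{-\kappa x/r(\sigma)}$, integration in $x$ yields $\kappa\cE(\phi_g)\leq\|g\|^2+C\|g\|_*^2$, so
\[
\kappa\big(2\Re\la g,\phi_g\ra-\cE(\phi_g)\big)\geq\|g\|^2-C\|g\|_*^2.
\]
Hence $|\la\sE g,g\ra|\leq C\|g\|_*^2$, and the first bound follows by polarisation. If $\phi$ is the maximiser for $g$, the difference of the left hand sides of the two displays equals $\kappa\cE(\phi-\phi_g)$, which is therefore at most $C\|g\|_*^2$. The trace of $\phi-\phi_g$ is $\kappa^{-1}\sE g$, so \eqref{eq:dirichlet} and \eqref{eq:N-upper} give
\[
|\la\sE g,f\ra|^2\leq\kappa^2\cE(\phi-\phi_g)\la\sN f,f\ra\leq C\|g\|_*^2\|f\|_-^2.\qedhere
\]
\end{proof}

\subsection{Coercivity and regularity}
For $\Re s>0$, let $\chi^\sharp:=(\bar s-\partial)^{-1}(s+\partial)\chi$. Note that $|\chi^\sharp_k|=|\chi_k|$ for all $k$.

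\begin{lemma}\label{lem:coercive}
If $\eps$ is small and $s\in\cS_{1/20}$, then
\[
\Re\la(P(s)-a)\chi,\chi^\sharp\ra\geq c\sum_k\frac{|s|^2+k^2}{1+|k|+\kappa}|\chi_k|^2.
\]
\end{lemma}
\begin{proof}
Let $f:=(s+\partial)\chi$, and write $s(s+\partial)^{-1}=T_1+iT_2$, where $T_1,T_2$ are Fourier multipliers with real symbols. Then $s\chi=(T_1+iT_2)f$ and $\bar s\chi^\sharp=(T_1-iT_2)f$, so the left hand side equals
\[
\la\sN^+f,f\ra+\varrho\la\sN^-T_1f,T_1f\ra-\varrho\la\sN^-T_2f,T_2f\ra.
\]
We have $|s+ik|^2\geq\frac{19}{20}(|s|^2+k^2)$. The symbol of $T_2$ is $-k\Re s/|s+ik|^2$, so it vanishes at $k=0$ and has modulus at most $\frac{10}{19}$. Since $|k|+\kappa\leq3\max(|k|,\kappa-1)$ for $k\neq0$, and $3\varrho(\frac{10}{19})^2\leq\frac{300}{361}$, the conclusion follows from \eqref{eq:N-zero} and \eqref{eq:N-lower}.
\end{proof}

For fixed $m$, $P(s)$ is a holomorphic family of elliptic operators of order $1$ and index $0$ on the circle. Let $\Lambda$ be the multiplier $(1+k^2+m^2)^{1/2}$, so that $\|\Lambda^\nu\cdot\|$ is the norm of $H^\nu(\Sigma)$ in the mode $m$, and set
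\[
\rho_m(s):=\|\Lambda^{-1/2}P(s)^{-1}\Lambda^{-1/2}\|_{L^2\to L^2}.
\]
If $A_0$ is a large absolute constant and $|s|\geq A_0\sqrt{1+\kappa}$, then the right hand side in Lemma~\ref{lem:coercive} absorbs the term $\la a\chi,\chi^\sharp\ra$. Thus $P(s)$ is invertible and
\begin{equation}\label{eq:large-s}
\rho_m(s)\leq C_\eps|s|^{-2}\qquad\text{for }s\in\cS_{1/20},\ |s|\geq A_0\sqrt{1+\kappa}.
\end{equation}
In particular, $P(s)^{-1}$ is meromorphic in $\C$.

\begin{lemma}\label{lem:regularity}
If $s\in\cS_{1/20}$ and $P(s)$ is invertible, then
\[
[\cP_m(s)^{-1}]_s\leq C_\eps\big(1+(\la m\ra+|s|)^2\rho_m(s)\big).
\]
\end{lemma}
\begin{proof}
Let $V:=(\Lambda+|s|)\Lambda^{-1/2}$. Lemma~\ref{lem:coercive} and the inequality $\|\chi\|^2\leq\|V\chi\|\|\Lambda^{-1/2}\chi\|$ give
\begin{equation}\label{eq:garding}
\|V\chi\|\leq C_\eps\big(\|V^{-1}P(s)\chi\|+\la m\ra\|\Lambda^{-1}V\chi\|\big).
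\end{equation}
Let $W:=V\Lambda^\nu=\Lambda^{\nu+1/2}+|s|\Lambda^{\nu-1/2}$. Since $\sN^\pm$ have order $-1$ on the surface $\Sigma$, we have, uniformly in $m$ and $s$,
\[
\|\Lambda^{1/2}[\sN^\pm,W]f\|+\|\Lambda^{-1/2}[a,W]f\|\leq C_\eps\|\Lambda^{-3/2}Wf\|.
\]
Consequently $\|V^{-1}[P(s),W]\chi\|\leq C_\eps\|\Lambda^{-1}VW\chi\|$. We apply \eqref{eq:garding} to $W\chi$ and obtain
\[
\|VW\chi\|\leq C_\eps\big(\|\Lambda^\nu P(s)\chi\|+\la m\ra\|\Lambda^{-1}VW\chi\|\big).
\]
In the last term, the frequencies with $\Lambda\geq2C_\eps\la m\ra$ are absorbed by the left hand side. The remaining ones contribute at most a constant times
\[
(\la m\ra+|s|)^2\la m\ra^{\nu-1/2}\|\Lambda^{-1/2}\chi\|\leq C_\eps(\la m\ra+|s|)^2\rho_m(s)\|\Lambda^\nu P(s)\chi\|.
\]
Since $VW=(\Lambda+|s|)^2\Lambda^{\nu-1}$, this proves the lemma.
\end{proof}

\subsection{Short waves}
We write $\lambda:=\sqrt\kappa$. The waves of almost zero frequency are those with $|k|\approx\lambda$.

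\begin{lemma}\label{lem:short}
There are absolute constants $\kappa_0\geq1$ and $\beta_0\in(0,\frac1{20}]$ with the following property. If $\eps$ is small and $\kappa\geq\kappa_0$, then there is $\mu\in[0,C/\lambda]$ such that
\[
\|P(s)^{-1}\|_{L^2\to L^2}\leq C\frac{1+\lambda|s|}{|s^2-\mu^2|}\qquad\text{for }s\in\cS_{\beta_0}\setminus\{\mu\},\ |s|\leq2A_0\lambda.
\]
\end{lemma}
\begin{proof}
In the first two steps, $s$ ranges over the whole disc $|s|\leq2A_0\lambda$.

\emph{Step 1.} We make Liouville's change of variables. Let $\sqrt{a_0}$ be the mean of $\sqrt a$. Define an angle $\vartheta$ by $\vartheta(0)=0$ and $\mathrm d\sigma/\mathrm d\vartheta=\alpha:=\sqrt{a_0/a}$, and let $\cT y:=\alpha^{1/2}y(\vartheta)$. Then $\delta:=\|\alpha-1\|_{C^2}=o(1)$. On $L^2(\mathrm d\vartheta)$ we have
\[
\cA(s):=\kappa\cT^*P(s)\cT=\diag(d_k(s))+R_1+R_2,
\]
where
\begin{align*}
d_k(s)&:=(s+ik)^2+\varrho s^2+a_0\kappa,\\
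R_1&:=2s(\alpha-1)\partial_\vartheta+s\,\partial_\vartheta\alpha+(1+\varrho)s^2(\alpha^2-1)+V_0,\\
R_2&:=\cT^*\big((s+\partial)\sE^+(s+\partial)+\varrho s^2\sE^-\big)\cT,
\end{align*}
and $V_0$ is a function, independent of $s$ and $\kappa$, with $|V_0|\leq C$. We use the norm
\[
\|y\|_+^2:=\sum_k\min(\kappa+k^2,\kappa+\kappa|k|)|y_k|^2.
\]
Its square is comparable to the infimum of $\kappa\|y_1\|^2+\|y_1'\|^2+\kappa\|y_2\|^2_{H^{1/2}(\R/2\pi\Z)}$ over $y=y_1+y_2$, so $\cT$ preserves it up to absolute constants. Hence $\|y\|_+^2$ is comparable to $\|\partial\chi\|_-^2+\kappa\|\chi\|^2$, where $\chi=\cT y$.

\emph{Step 2.} We eliminate the high frequencies. By \eqref{eq:N-lower} and \eqref{eq:N-upper},
\[
-\Re\la\cA(s)y,y\ra\geq c\|y\|_+^2-C\kappa\|y\|^2.
\]
Let $\cV_{\rm lo}$ and $\cV_{\rm hi}$ consist of the functions with frequencies $|k|\leq A\lambda$ and $|k|>A\lambda$. If $\lambda\geq A$, then $\|y\|_+\geq A\lambda\|y\|$ on $\cV_{\rm hi}$. We fix $A$ so large that $-\cA(s)$ is coercive on $\cV_{\rm hi}$ for the norm $\|\cdot\|_+$.

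Let $y\in\cV_{\rm lo}$ and $\chi=\cT y$. Then $\|R_1y\|+\|R_1^*y\|\leq C(1+\delta\lambda|s|)\|y\|$ and $\|\partial\chi\|_*+\|s\chi\|_*\leq C\|y\|$. By Lemma~\ref{lem:layer}, the compression of $R_2$ to $\cV_{\rm lo}$ has norm at most $C$, and for $\wt y\in\cV_{\rm hi}$
\[
|\la\cA(s)y,\wt y\ra|+|\la\cA(s)\wt y,y\ra|\leq C(1+\delta|s|)\|y\|\|\wt y\|_+.
\]
It follows that the Schur complement of $\cA(s)$ on $\cV_{\rm lo}$ is holomorphic and has the form
\begin{equation}\label{eq:schur}
\cA_{\rm lo}(s)=\diag(d_k(s))+R(s),\qquad\|R(s)\|\leq C_0(1+\delta\lambda|s|).
\end{equation}
Whenever it is invertible, the formula for the inverse of a block matrix gives
\begin{equation}\label{eq:block}
\|P(s)^{-1}\|_{L^2\to L^2}\leq C\big(1+\kappa\|\cA_{\rm lo}(s)^{-1}\|\big).
\end{equation}

\emph{Step 3.} Let $s>0$. If $|k|\geq s/2$, we use $\Im d_k=2ks$, and otherwise $\Re d_k\geq\frac34s^2$. In both cases $|d_k|\geq cs(s+|k|)$, and then $|a_0\kappa-k^2|\leq C|d_k|$. These bounds persist in a small sector $\cS_{\beta_0}$. Considering separately $|k|\geq\lambda/2$ and $|k|<\lambda/2$, we get
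\[
|d_k(s)|\geq c_0\big(\lambda|s|+|a_0\kappa-k^2|\big),\qquad s\in\cS_{\beta_0}.
\]
Let $C_1:=4C_0/c_0$. For small $\eps$ and $s\in\cS_{\beta_0}$, \eqref{eq:schur} and \eqref{eq:block} yield
\begin{equation}\label{eq:nonresonant}
\|P(s)^{-1}\|_{L^2\to L^2}\leq C\lambda/|s|\qquad\text{if }\lambda|s|+\min_k|a_0\kappa-k^2|\geq C_1.
\end{equation}
If the minimum is at least $C_1$, the lemma holds with $\mu=0$.

\emph{Step 4.} Otherwise, there is an integer $k_0\in[\lambda/2,2\lambda]$ with $|a_0\kappa-k_0^2|<C_1$. Put $z:=2k_0s$, and let $z$ range over a disc $|z|\leq Z$, where $Z\geq1$ is an absolute constant to be chosen. We assume that $\delta Z\leq1$ and that $\kappa_0$ is large in terms of $Z$. Then $\|R(s)\|\leq2C_0$, $|d_{\pm k_0}\mp iz|\leq C_1+1$, and $|d_k|\geq\lambda/2$ for the other frequencies of $\cV_{\rm lo}$. The Schur complement on the frequencies $\pm k_0$ is therefore a holomorphic $2\times2$ matrix
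\[
M(z)=\diag(iz,-iz)+O(1),
\]
where the bound on the remainder does not depend on $Z$. The symmetries \eqref{eq:symmetries} pass to $M$, so $\det M(z)=\Delta(z^2)$, with $\Delta$ holomorphic and real on the real axis. Moreover, $|\Delta(z^2)-z^2|\leq C_2Z$.

Fix $Z\geq\max(2C_2,4C_1)$. By Rouch\'e's theorem, $\Delta$ has exactly one zero $w_0$ in the disc of radius $Z^2$. It is necessarily real, and $|w_0|\leq Z^2/2$. By the maximum principle, $|z^2-w_0|\leq3|\Delta(z^2)|$, hence
\[
\|\cA_{\rm lo}(s)^{-1}\|\leq C|z^2-w_0|^{-1}.
\]
Set $\mu:=\sqrt{\max(w_0,0)}/(2k_0)$. On $\cS_{\beta_0}$ we have $|z^2-w_0|\geq4k_0^2|s^2-\mu^2|$. The lemma follows from \eqref{eq:block} if $\lambda|s|\leq C_1$, and from \eqref{eq:nonresonant} if $\lambda|s|\geq C_1$.
\end{proof}

\subsection{Long waves}
\begin{lemma}\label{lem:long}
If $\eps$ is small and $\kappa\leq\kappa_0$, then $\cP_m(s)^{-1}$ has a pole of order at most $2$ at $s=0$. If $|m|\leq3$, then $(1-\Pi)\cP_m(s)^{-1}$ has a pole of order at most $1$ there.
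\end{lemma}
\begin{proof}
It suffices to prove this eventually along any sequence with $\eps\to0$ and $\kappa\to\kappa_\infty$ which stays in one of the two cases below. Write
\[
P(s)=P_0+sP_1+s^2P_2,\qquad P_0=\partial\sN^+\partial+a,\quad P_1=\partial\sN^++\sN^+\partial,\quad P_2=\sN^++\varrho\sN^-.
\]
We regard these as operators from $H^{1/2}$ to $H^{-1/2}$ on the circle. By \eqref{eq:N-zero}, $P_0$ converges in norm to $\diag(d_k)$, where now $d_0:=1$ and $d_k:=1-k^2/g_k(\kappa_\infty)$. Observe that if the pole has order $2$, then the range of its leading coefficient is contained in $\ker P_0$.

\emph{Case 1: $m=0$ or $\kappa\geq1$.} By Lemma~\ref{lem:neumann}, $P_1$ and $P_2$ are uniformly bounded. If no $d_k$ vanishes, then $P_0$ is invertible. Otherwise $d_k$ vanishes for exactly one pair $\pm k_0$, and the Schur complement on these frequencies is $M_0+sM_1+s^2M_2+\ldots$, with
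\[
M_0=o(1),\qquad M_1=\frac{2ik_0}{g_{k_0}(\kappa_\infty)}\diag(1,-1)+o(1),\qquad M_2=O(1).
\]
The coefficient of $s^2$ in its determinant is $\det M_1+o(1)\neq0$, so the pole has order at most $2$. If $\dim\ker P_0=2$, then $M_0=0$ and the pole is simple. Hence, if $m=0$ and the pole is double, $\ker\cP_0(0)$ is spanned by the translation along the axis, which is annihilated by $1-\Pi$.

\emph{Case 2: $m\neq0$ and $\kappa<1$.} Now $d_k\leq-|k|/6$ for $|k|\geq2$. Consider $P_0$ as a self-adjoint operator on all of $L^2(\mathrm d\sigma)$. This also makes sense for $m=0$, which we use for comparison. Let $\ell_{\rm o}(m)$ be its largest eigenvalue on odd functions, and $\ell_{\rm e}(m)$ its second largest eigenvalue on even functions. By the min-max principle, the subsequent eigenvalues of each parity are at most $-c$. The largest even eigenvalue is positive, since $\la P_01,1\ra>0$.

Translations provide an odd null vector for $m=0$. For $|m|=1$ they provide the even null vector $\chi_*:=r\bn_r$, where $\bn_r$ is the radial component of $\bn$. Thus $\ell_{\rm o}(0)=\ell_{\rm e}(1)=0$. By \eqref{eq:dirichlet}, $\la P_0\chi,\chi\ra$ is strictly increasing in $|m|$ for each non-constant $\chi$. It follows that $\ell_{\rm o}(m)>0$ for $|m|\geq1$, and $\ell_{\rm e}(m)>0$ for $|m|\geq2$. So $P_0$ is invertible if $|m|\geq2$, and its kernel is spanned by $\chi_*$ if $|m|=1$.

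Let $|m|=1$. The operator $P_1$ is skew-symmetric and reverses parity, so the Schur complement on $\chi_*$ is a positive multiple of
\[
s^2\big(\la P_2\chi_*,\chi_*\ra+\la P_0^{-1}P_1\chi_*,P_1\chi_*\ra\big)+O(s^3),
\]
where $P_0$ is inverted on odd functions. The first term in the bracket is positive. We have $\chi_*\to\cos\sigma$, and the mean of $\chi_*$ is $O(\eps)$ because $\int\bn_r\ud\sigma=0$. Therefore \eqref{eq:N-zero} and the last assertion of Lemma~\ref{lem:neumann} give $P_1\chi_*\to-2\sin\sigma$ in $H^{-1/2}$. The eigenvalue $\ell_{\rm o}(1)$ is positive and tends to $0$, its eigenvector tends to a multiple of $\sin\sigma$ in $H^{1/2}$, and $-P_0$ is uniformly coercive on the odd functions orthogonal to this eigenvector. Hence the second term is at least $c/\ell_{\rm o}(1)-C>0$. The pole has order $2$, and its leading coefficient is annihilated by $1-\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:resolvent}]
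Let $m_0:=\kappa_0/\eps$. By \eqref{eq:large-s}, the resolvents with $|m|\leq m_0$ have finitely many poles in $\cS_{\beta_0}$ altogether. Choose $\beta\leq\beta_0$ such that those in $\cS_\beta$ are real, and let the zeros of $B_m$ be these poles of $\cP_m^{-1}$, repeated according to their orders. For these modes, (i) and (iii) follow from Lemma~\ref{lem:long} for bounded $s$, and from \eqref{eq:large-s} and Lemma~\ref{lem:regularity} for large $s$.

For $|m|>m_0$, let $B_m(s):=(s-\mu)/(s+\mu)$, with $\mu$ given by Lemma~\ref{lem:short}. We have $|B_m|\leq1$ on $\cS_\beta$ and $\rho_m(s)\leq|m|^{-1}\|P(s)^{-1}\|_{L^2\to L^2}$. Thus Lemma~\ref{lem:regularity}, Lemma~\ref{lem:short} and \eqref{eq:large-s} give
\[
[\cR_m(s)]_s\leq C_\eps\begin{cases}1+|m|(1+\lambda|s|)|s+\mu|^{-2},&|s|\leq2A_0\lambda,\\1+m^2|s|^{-2},&|s|\geq2A_0\lambda.\end{cases}
\]
Since $\lambda^2=\eps|m|$, $\mu\lambda\leq C$ and $|s+\mu|\geq\max(|s|,\mu)$, we obtain (i) and (ii).
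\end{proof}

\section{The linear equation in complex time}\label{sec:time}
\subsection{Holomorphic functions in a sector}
Fix $\beta$ as in Proposition~\ref{prop:resolvent}. For $T\geq3$, let
\[
S:=\{t\in\C:|\arg(t-T)|<\pi/2-\beta/4\}.
\]
From now on, constants may depend on the rings, on $n$ and on $\beta$, but not on $T$. We write $\tau:=\Re t$, and note that $\tau\leq|t|\leq C\tau$ on $S$. For a Banach space $F$ and $p\geq1$, let $\cB_p=\cB_p(F)$ be the space of holomorphic functions $f:S\to F$ with finite norm
\[
\|f\|_p:=\sup_{t\in S}\tau^p\big(\|f(t)\|+\omega_p(t)\|f'(t)\|\big),\qquad\omega_p(t)^2:=\frac\tau p\min\Big(\dist(t,\partial S),\frac\tau p\Big).
\]
Such functions extend continuously to $\overline S$. If $p\leq p'$, then $\omega_{p'}\leq\omega_p\leq(p'/p)\omega_{p'}$. Consequently,
\begin{equation}\label{eq:algebra}
\|fg\|_{p+p'}\leq\|f\|_p\|g\|_{p'},\qquad\|f\|_p\leq(T/e)^{p-p'}\|f\|_{p'}\quad\text{if }p\leq p',
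\end{equation}
where $fg$ denotes any bilinear product of norm at most $1$. The operator $D^{-1}f(t):=\int_0^\infty f(t+x)\ud x$ satisfies
\begin{equation}\label{eq:integration}
\|D^{-1}f\|_{p-1}\leq\frac4p\|f\|_p,\qquad p\geq2.
\end{equation}

For $\arg s=\pm\beta$, we define
\[
(s-D)^{-1}f(t):=-\int_0^{\infty e^{\pm i(\pi-\beta)/2}}e^{sz}f(t+z)\ud z.
\]
By rotating the ray of integration, this extends holomorphically in $s$ to the exterior of $\cS_\beta$, where it is $O(1/|s|)$. Let $\fm$ be a bounded holomorphic function near $\cS_\beta$, with values in the operators between two Banach spaces. We set
\begin{equation}\label{eq:calculus}
\fm(D)f:=\frac1{2\pi i}\int_{\partial\cS_\beta}\fm(s)\big((s-D)^{-1}f-(s+s_0)^{-1}f\big)\ud s,
\end{equation}
with the positive orientation. By Cauchy's theorem, the result does not depend on $s_0>0$. The next lemma is a version of Dore's theorem \cite{Dore} on the functional calculus in real interpolation spaces. We include the proof because we need uniformity in $p$.

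\begin{lemma}\label{lem:multiplier}
For $p\geq2$, we have $\|\fm(D)f\|_p\leq C\sup_{\cS_\beta}\|\fm\|\,\|f\|_p$, where $C$ depends only on $\beta$.
\end{lemma}
\begin{proof}
Let $\|f\|_p=1$. Fix $t$, and put $\ell:=\tau/p$ and $d:=\min(\dist(t,\partial S),\ell)$. On the rays of integration, with $x=|z|$, we have $|e^{sz}|\leq e^{-c|s|x}$, and both $\Re(t+z)$ and $\dist(t+z,\partial S)$ exceed their values at $z=0$ by at least $cx$. Hence
\[
\tau^p\|f(t+z)\|\leq\frac{C}{(1+x/\ell)^2},\qquad\tau^p\|f'(t+z)\|\leq\frac C{\sqrt{\ell x}},\qquad\tau^p\|f''(t+z)\|\leq\frac C{d\sqrt{\ell d}}.
\]
The last bound is Cauchy's inequality on a disc of radius $d/2$, on which the weight changes by a bounded factor. Writing $R_s:=(s-D)^{-1}$, we deduce
\[
\tau^p\|R_sf(t)\|\leq C\ell,\qquad\tau^p\|R_sf'(t)\|\leq\frac C{\sqrt{\ell|s|}},\qquad\tau^p\|R_sf''(t)\|\leq\frac C{|s|d\sqrt{\ell d}}.
\]
In \eqref{eq:calculus} we use these bounds directly for $|s|\leq s_0$, and after substituting $R_sf=s^{-1}(f-R_sf')$ for $|s|\geq s_0$. The choice $s_0=1/\ell$ gives $\tau^p\|\fm(D)f(t)\|\leq C\sup\|\fm\|$. The derivative of $\fm(D)f$ is given by \eqref{eq:calculus} with $f'$ in place of $f$, and the choice $s_0=1/d$ gives $\tau^p\sqrt{\ell d}\,\|(\fm(D)f)'(t)\|\leq C\sup\|\fm\|$.
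\end{proof}

The usual rules of the calculus of sectorial operators \cite{Haase} apply. Indeed, $\fm(D)$ commutes with differentiation. If $\fm$ and $s\fm$ are bounded, then $(s\fm)(D)=D\fm(D)$, because $DR_s=sR_s-1$. For $\mu>0$, the residue theorem shows that the symbol $(s+\mu)^{-1}$ gives $(D+\mu)^{-1}$, and hence the symbol $1$ gives the identity. If $\|\fm(s)\|\leq C(|s|^{-K}+|s|^L)$ for some integers $K,L\geq0$, and $f\in\cB_p$ with $p\geq K+2$, we set
\[
\fm(D)f:=(1+D)^L\fm_0(D)(1+pD^{-1})^Kf,\qquad\fm_0(s):=(1+s)^{-L}(1+p/s)^{-K}\fm(s).
\]
By the rules above, this does not depend on the admissible choice of $K$, $L$ and $p$, and $(s\fm)(D)=D\fm(D)$ remains true. Lemma~\ref{lem:multiplier} and \eqref{eq:integration} give the estimate which removes the loss of derivatives: for $K\leq2$, and uniformly in $p\geq K+2$,
\begin{equation}\label{eq:gain}
\|\fm(s)\|\leq(1+p/|s|)^K\ \text{ on }\cS_\beta\quad\Longrightarrow\quad\|\fm(D)f\|_{p-K}\leq C\|f\|_p.
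\end{equation}

The real poles of the resolvent are treated by the following lemma. An operator is called \emph{real} if it commutes with the involution $f\mapsto\overline{f(\bar t)}$.

\begin{lemma}\label{lem:ode}
Let $\mu>0$ and $p\geq3$. The operator $D-\mu$ has
\begin{enumerate}[(a)]
\item a real right inverse $\cB_p\to\cB_{p-1}$ whose norm is bounded independently of $\mu$, $p$ and $T$;
\item a real right inverse $\cB_p\to\cB_p$ whose norm is bounded independently of $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\|f\|_p=1$. We solve $g'+\mu g=-f$.

(a) Let $t_*:=\max(T,p/\mu)$ and $g(t):=-\int_{t_*}^te^{-\mu(t-z)}f(z)\ud z$. With $x=\Re z$, the integrand is bounded by $\tau^{-p}E(x)$, where $E(x):=e^{-\mu(\tau-x)}(\tau/x)^p$. Since $E$ decreases for $x<p/\mu$ and increases afterwards, $E\leq1$ between $t_*$ and $\tau$.

If $\mu\tau\leq4p$, we integrate along the real axis and then vertically. This gives $\|g(t)\|\leq C\tau^{1-p}$. Indeed, the claim is clear if $t_*\leq2\tau$. Otherwise $t_*=p/\mu$ and $E(x)\leq(\tau/x)^{p/2}$ on $[\tau,t_*/2]$, so $E(x)\leq(2\tau/x)^{3/2}$ on $[\tau,t_*]$.

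If $\mu\tau>4p$, we integrate along the straight segment, on which $|\mathrm dz|\leq C\ud x$. Since $E(x)\leq e^{-\mu(\tau-x)/2}$ for $2p/\mu\leq x\leq\tau$, we get $\|g(t)\|\leq C\tau^{-p}p/\mu$.

In both cases $\|g(t)\|\leq C\tau^{-p}\min(\tau,p/\mu)$. The equation then gives $\|g'(t)\|\leq Cp\tau^{-p}$, and so $\|g\|_{p-1}\leq C$.

(b) Take the solution with $g(T)=-f(T)/\mu$. We integrate along the segment from $T$ to $t$, on which $\tau/x\leq1+\tau-x$, and get $\|g(t)\|\leq C(\mu,p)\tau^{-p}$. By the choice of the initial value, $g'(t)=-\int_T^te^{-\mu(t-z)}f'(z)\ud z$. On this segment $\dist(z,\partial S)$ is proportional to $x-T$, hence
\[
\tau^p\omega_p(t)\|g'(t)\|\leq C\int_T^\tau e^{-\mu(\tau-x)}(1+\tau-x)^{p+1}\Big(\frac{\tau-T}{x-T}\Big)^{1/2}\ud x\leq C(\mu,p).\qedhere
\]
\end{proof}

\subsection{Solution of the linear equation}
Suppose that the rotations about the axis of the ring act isometrically on $F$. Let $\cX_p=\cX_p(F)$ be the space of sums $f=\sum_{m\in\Z}f_m$, where $f_m$ takes values in the mode $m$, with the norm
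\[
\|f\|_{\cX_p}:=\sum_m\|f_m\|_{p+|m|/10}.
\]
An equivariant multilinear map adds the modes of its arguments. By \eqref{eq:algebra} and the triangle inequality for $|m|$, an equivariant $k$-linear map therefore acts from $(\cX_p)^k$ to $\cX_{kp}$ without increase of its norm.

\begin{proposition}\label{prop:linear}
Let $f_1$ and $f_2$ take values in $\dot H^{n+1}$ and $\dot H^n$. In each of the two cases below, there is a real linear map $(f_1,f_2)\mapsto\zeta\in\cB_2(H_0^{n+1})$, preserving the modes, such that
\begin{equation}\label{eq:linear}
\cP(D)\zeta=\partial_tf_1+f_2,
\end{equation}
and such that $(\eta,\xi):=((1-\Pi)\zeta,\partial_t\zeta)$, as a function with values in $H_0^{n+1}\times H_0^n$, satisfies the stated bound.
\begin{enumerate}[(a)]
\item If $f_1,f_2\in\cX_5$, then $\|(\eta,\xi)\|_{\cX_3}\leq C(\|f_1\|_{\cX_5}+\|f_2\|_{\cX_5})$.
\item If $f_1\in\cB_3$ and $f_2\in\cB_4$ contain only modes $|m|\leq3$, then $\|(\eta,\xi)\|_3\leq C(\|f_1\|_3+\|f_2\|_4)$.
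\end{enumerate}
\end{proposition}
\begin{proof}
We work in one mode. If $(D-\mu)g=f$, then $(D-\mu)(D+\mu)^{-1}(f+2\mu g)=f$. Applying this to each factor of $B_m$, we find $\wt f_i$ such that $B_m(D)\wt f_i=f_i$. We use Lemma~\ref{lem:ode}(b) if $|m|\leq m_0$, and Lemma~\ref{lem:ode}(a) if $|m|>m_0$. Since $\cP_m\cR_m=B_m$, the function
\[
\zeta:=\cR_m(D)\wt f_2-(s\cR_m)(D)\wt f_1
\]
solves \eqref{eq:linear}. The construction is real, because $\cP$ has real coefficients and $B_{-m}=B_m$. Up to sign, the symbols which produce $\eta$ and $\xi$ are
\begin{align*}
(1-\Pi)\cR_m&:\dot H^n\to H^{n+1},&s\cR_m&:\dot H^n\to H^n&&\text{(acting on }\wt f_2),\\
s(1-\Pi)\cR_m&:\dot H^{n+1}\to H^{n+1},&s^2\cR_m&:\dot H^{n+1}\to H^n&&\text{(acting on }\wt f_1).
\end{align*}
Each of them has norm at most $C[\cR_m]_s$.

In case (a), put $p:=5+|m|/10$, so that $\la m\ra\leq10p$. By Proposition~\ref{prop:resolvent}(i) and \eqref{eq:gain} with $K=2$, the four symbols map $\cB_p$ to $\cB_{p-2}$ uniformly in $m$. If $|m|\leq m_0$ or $B_m=1$, then $\|\wt f_i\|_p\leq C\|f_i\|_p$ and we are done. Otherwise $\wt f_i=f_i+2\mu_mg_i$, with $\|g_i\|_{p-1}\leq C\|f_i\|_p$. The second term is handled by Proposition~\ref{prop:resolvent}(ii) and \eqref{eq:gain} with $K=1$. It remains to sum over $m$.

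In case (b), we have $\|\wt f_1\|_3\leq C\|f_1\|_3$ and $\|\wt f_2\|_4\leq C\|f_2\|_4$, so $\zeta\in\cB_2$ by \eqref{eq:gain}. By Proposition~\ref{prop:resolvent}(i) and (iii), the symbols acting on $\wt f_2$ are $O(1+1/|s|)$ and those acting on $\wt f_1$ are bounded. We conclude by \eqref{eq:gain}, with $K=1$ and $K=0$ respectively.
\end{proof}

\section{Many rings}\label{sec:many}
We now consider the rings of Theorem~\ref{thm:main}. We choose $R$ and $\beta$ which are suitable for all of them, and attach the index $j$ to the objects associated with the $j$-th ring. In particular, the modes in $\cX_p(\cU_j)$ refer to the axis of that ring. Let $\mathbb B$ be the open unit ball of $\prod_j\cX_{5/2}(\cU_j)$. If $T$ is large, the values of any $\bu=(\bu_j)\in\mathbb B$ lie in the neighbourhoods given by Lemma~\ref{lem:analytic}. We set
\begin{equation}\label{eq:q}
q_j(t):=x_j+v_jt-D^{-1}(w_j+b_j)(t).
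\end{equation}

\subsection{The incident flow}
In view of \eqref{eq:layer}, the potential created near the $j$-th ring by the other ones is
\begin{equation}\label{eq:incident}
\wt\varphi_j(t,y):=\sum_{i\neq j}\int_{\partial B_R}\big(G(y-y'+q_j-q_i)-G(-y'+q_j-q_i)\big)\cM_i(\bu_i)(y')\ud y'.
\end{equation}
For complex arguments, $G((v_j-v_i)t+z)$ means $t^{-1}G(v_j-v_i+z/t)$. Since $v_j\neq v_i$, this is holomorphic for $t\neq0$ and $z\in\C^3$ with $|z|\leq c|t|$. Let $\wt\varphi_{j,l}$ be the homogeneous part of degree $l$ of $\wt\varphi_j$. It contains only modes $|m|\leq l$.

\begin{lemma}\label{lem:incident}
If $T$ is large, then $\bu\mapsto\wt\varphi_{j,l}$ is holomorphic from $\mathbb B$ to $\cB_{l+2}(\cH)$, and
\[
\|\wt\varphi_{j,l}\|_{l+2}\leq C^l,\qquad\sum_{l\geq4}\|\wt\varphi_{j,l}\|_{\cX_5}\leq C.
\]
\end{lemma}
\begin{proof}
Let $\cM\in L^2_0(\partial B_R)$, $|t|\geq T/2$ and $|z-x_j+x_i|\leq2$. The function
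\[
y\mapsto\int_{\partial B_R}G\big((v_j-v_i)t+z+y-y'\big)\cM(y')\ud y'
\]
is harmonic, and holomorphic for $|y|\leq c|t|/2$. As $\cM$ has mean zero, it is bounded there by $C|t|^{-2}\|\cM\|$. By Cauchy's inequality, its part of degree $l$ has the form $F_l(t,z)\cM$, where $F_l$ is holomorphic and $\|F_l(t,z)\|_{L^2_0\to\cH}\leq C^l|t|^{-l-2}$. Using Cauchy's inequality again, we get the same bound, with a larger $C$, for $t\,\partial_tF_l$ and $\partial_zF_l$ when $|t|\geq T$ and $|z-x_j+x_i|\leq1$.

We substitute $z=q_j-q_i-(v_j-v_i)t$ and $\cM=\cM_i(\bu_i)$. Since $\omega_{l+2}\leq\omega_{5/2}\leq\tau$, the quantities $\omega_{l+2}|z'|$, $\|\cM\|$ and $\omega_{l+2}\|\partial_t\cM\|$ are bounded. This proves the first estimate. The map is bounded, and holomorphic for each fixed $t$, hence holomorphic. Finally, for $l\geq4$, \eqref{eq:algebra} gives
\[
\|\wt\varphi_{j,l}\|_{\cX_5}\leq(2l+1)C^l(T/e)^{3-9l/10}\leq(2l+1)C^l(T/e)^{-l/10},
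\]
which is summable if $T$ is large.
\end{proof}

\subsection{The fixed point}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Psi_j^{\rm nl}:=\Psi_j-\Psi_j'(0)$ and $Q_j^{\rm nl}:=Q_j-Q_j'(0)$. By Lemma~\ref{lem:analytic}, these are sums over $k\geq2$ of equivariant $k$-linear maps of norm at most $C^k$. For $\bu\in\mathbb B$, the $k$-th term has norm at most $C^k$ in $\cX_{5k/2}$, hence at most $C^k(T/e)^{5-5k/2}$ in $\cX_5$. For large $T$, the maps $\Psi_j^{\rm nl}$ and $Q_j^{\rm nl}$ are thus holomorphic from $\mathbb B$ to $\cX_5$, and bounded uniformly in $T$.

Given $\bu\in\mathbb B$, define $\wt\varphi_j$ by \eqref{eq:q} and \eqref{eq:incident}, and consider \eqref{eq:linear} with
\[
f_1:=\Psi_j'(0)(0,0,\wt\varphi_j)+\Psi_j^{\rm nl}(\bu_j),\qquad f_2:=Q_j'(0)(0,0,\wt\varphi_j)+Q_j^{\rm nl}(\bu_j).
\]
We split the data in two parts. The first one is the contribution of $\wt\varphi_{j,l}$ for $l\leq3$. It contains only modes $|m|\leq3$, and it is bounded in $\cB_3\times\cB_4$, because $Q_j'(0)(0,0,\wt\varphi_{j,1})=0$ by Lemma~\ref{lem:analytic}. We apply Proposition~\ref{prop:linear}(b) to it. The second part is bounded in $\cX_5\times\cX_5$, and we apply Proposition~\ref{prop:linear}(a). Let $\zeta_j$ be the sum of the two solutions, and
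\[
\Phi(\bu)_j:=\big((1-\Pi_j)\zeta_j,\ \partial_t\zeta_j,\ \wt\varphi_j\big).
\]
Each $\Phi(\bu)_j$ is the sum of a bounded element of $\cX_3$ and of a bounded element of $\cB_3$ with modes $|m|\leq3$. Hence, by \eqref{eq:algebra},
\begin{equation}\label{eq:Phi}
\|\Phi(\bu)_j\|_3\leq C,\qquad\|\Phi(\bu)_j\|_{\cX_{5/2}}\leq CT^{-1/5}.
\end{equation}
The map $\Phi$ is holomorphic on $\mathbb B$. By \eqref{eq:Phi} and Cauchy's inequality, for large $T$ it is a contraction of the closed ball of radius $\frac12$. Let $\bu$ be its fixed point. Since $\Phi$ commutes with $\bu\mapsto\overline{\bu(\bar t)}$, the fixed point is real for real $t$.

We check that $\bu$ yields a solution of \eqref{eq:euler} for $t>T$. Equations \eqref{eq:kinematic} hold by construction, and Lemma~\ref{lem:linearisation} gives
\begin{equation}\label{eq:solved}
\partial_t\Psi_j(\bu_j)+Q_j(\bu_j)=-\cP_j(D)\zeta_j+\partial_tf_1+f_2=0,
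\end{equation}
where $\cP_j$ denotes the operator $\cP$ of the $j$-th ring. Let $\Sigma(t)$ be the union of the surfaces $q_j+\Sigma_{\eta_j}$, which lie in the disjoint balls $q_j+B_R$. Define $u:=u_j^-(x-q_j)$ inside the $j$-th surface, and $u:=\sum_iu_i^{\rm s}(x-q_i)$ outside all of them. Since $\varphi_j=\wt\varphi_j$, the outer field equals $u_j^+(x-q_j)$ in $q_j+B_R$. Thus $u$ is divergence-free and curl-free on each side of $\Sigma(t)$, and satisfies the kinematic conditions. Its circulations are constant, so the momentum equations define a pressure in $\Omega^+(t)$ and in each core, up to a function of time in each of these regions. By \eqref{eq:bernoulli} and \eqref{eq:solved}, the jump of the pressure is constant on each component of $\Sigma(t)$. We choose the function of time in each core so that the jump vanishes.

Finally, set $h_j:=h(\cdot,\eta_j)$. Estimate \eqref{eq:main} follows from \eqref{eq:q} and the first bound in \eqref{eq:Phi}. By the proof of Lemma~\ref{lem:analytic}, the field equal to $u_j^{\rm s}$ outside $\Sigma_{\eta_j}$ and to $u_j^-$ inside converges to $u_{*,j}$ in $L^2(\R^3)$. On the other cores it is $O(t^{-3})$. Together with \eqref{eq:main}, this gives \eqref{eq:main-L2}.
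\end{proof}

\begin{thebibliography}{99}
\bibitem{AJY} K.~Abe, I.-J.~Jeong and Y.~Yao, \emph{Stability for multiple Lamb dipoles}, arXiv:2507.16474.
\bibitem{CO} R.~E.~Caflisch and O.~F.~Orellana, \emph{Singular solutions and ill-posedness for the evolution of vortex sheets}, SIAM J. Math. Anal. 20 (1989).
\bibitem{CT} O.~Costin and S.~Tanveer, \emph{Nonlinear evolution PDEs in $\R^+\times\C^d$: existence and uniqueness of solutions, asymptotic and Borel summability}, arXiv:math/0608290.
\bibitem{CMM} R.~C\^ote, Y.~Martel and F.~Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DPMP} J.~D\'avila, M.~del Pino, M.~Musso and S.~Parmeshwar, \emph{Global in time vortex configurations for the 2D Euler equations}, arXiv:2310.07238.
\bibitem{DPMW} J.~D\'avila, M.~del Pino, M.~Musso and J.~Wei, \emph{Leapfrogging vortex rings for the 3-dimensional incompressible Euler equations}, arXiv:2207.03263.
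\bibitem{Dore} G.~Dore, \emph{$H^\infty$ functional calculus in real interpolation spaces}, Studia Math. 137 (1999).
\bibitem{DR} J.~Duchon and R.~Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations 73 (1988).
\bibitem{Ebin} D.~G.~Ebin, \emph{Ill-posedness of the Rayleigh--Taylor and Helmholtz problems for incompressible fluids}, Comm. Partial Differential Equations 13 (1988).
\bibitem{EFM} A.~Enciso, A.~J.~Fern\'andez and D.~Meyer, \emph{Vortex-sheet desingularization for three-dimensional ideal fluids}, arXiv:2607.19233.
\bibitem{GHH} C.~Garc\'ia, Z.~Hassainia and T.~Hmidi, \emph{Time-periodic leapfrogging vortex rings in the 3D Euler equations}, arXiv:2603.21644.
\bibitem{Haase} M.~Haase, \emph{The Functional Calculus for Sectorial Operators}, Birkh\"auser, 2006.
\bibitem{Hicks} W.~M.~Hicks, \emph{On the steady motion and small vibrations of a hollow vortex}, Phil. Trans. R. Soc. London 175 (1884).
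\bibitem{KMR} J.~Krieger, Y.~Martel and P.~Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{Martel} Y.~Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005).
\bibitem{MS} D.~Meyer and C.~Seis, \emph{Steady ring-shaped vortex sheets}, arXiv:2409.08220.
\bibitem{MRT} M.~Ming, F.~Rousset and N.~Tzvetkov, \emph{Multi-solitons and related solutions for the water-waves system}, SIAM J. Math. Anal. 47 (2015).
\bibitem{Nishida} T.~Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. 12 (1977).
\bibitem{Pock} H.~C.~Pocklington, \emph{The complete system of the periods of a hollow vortex ring}, Phil. Trans. R. Soc. London A 186 (1895).
\bibitem{Sim} Y.-J.~Sim, \emph{Stability of oppositely-propagating pair of Hill's spherical vortices}, arXiv:2507.19935.
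\bibitem{SSBF} C.~Sulem, P.-L.~Sulem, C.~Bardos and U.~Frisch, \emph{Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability}, Comm. Math. Phys. 80 (1981).
\bibitem{Taylor} M.~E.~Taylor, \emph{Partial Differential Equations II}, Springer, 1996.
\bibitem{Thomson} J.~J.~Thomson, \emph{A Treatise on the Motion of Vortex Rings}, Macmillan, 1883.
\bibitem{Wasow} W.~Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.
\bibitem{WT} S.~E.~Widnall and C.-Y.~Tsai, \emph{The instability of the thin vortex ring of constant vorticity}, Phil. Trans. R. Soc. London A 287 (1977).
\end{thebibliography}

\end{document}
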